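\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\Mod}{\mathop{\rm Mod}\nolimits}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\age}{\mathop{\rm age}\nolimits}
\newcommand{\fix}{\mathop{\rm fix}\nolimits}
\newcommand{\Def}{\mathop{\rm Def}\nolimits}

\begin{document}

\begin{center}
\large \bf The Kodaira dimension of Galois covers \\
of the moduli space of curves
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.5cm}

\begin{quote}
{\small We prove that the cover of the moduli space of curves of genus $g\geqslant 3$ defined by a proper normal subgroup of finite index in the mapping class group is of general type. There is exactly one exception, the rational variety of curves of genus 3 with a level 2 structure. For $g\geqslant 4$ the cover is of general type for every subgroup of finite index, normal or not, such that a non-separating Dehn twist fixes a sufficiently small proportion of its cosets.

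Bibliography: 25 items.}
\end{quote}

\section*{Introduction}

{\bf 0.1. The moduli space and its covers.} The ground field is ${\mathbb C}$. Let $g\geqslant 3$, let ${\cal T}_g$ be the Teichm\"uller space and $\Mod_g$ the mapping class group of a closed oriented surface of genus $g$. The quotient $M_g={\cal T}_g/\Mod_g$ is the moduli space of curves. It is uniruled for $g\leqslant 15$, see \cite{BV} and the references there. In large genus the following fact is known \cite{HM,EH,FJP}.

{\bf Theorem 0.1.} {\it For $g\geqslant 22$ the variety $M_g$ is of general type.}

A subgroup $\Gamma\subset\Mod_g$ of finite index $d$ defines a quasi-projective variety
$$
M_\Gamma={\cal T}_g/\Gamma,
$$
the moduli space of curves with a {\it level structure of type} $\Gamma$. The morphism $M_\Gamma\to M_g$ is finite of degree $d$, and it is a Galois cover if $\Gamma$ is normal. The classical example is the {\it abelian level} $\ell$, where $\Gamma$ is the kernel $\Mod_g[\ell]$ of the homomorphism $\Mod_g\to{\rm Sp}_{2g}({\mathbb Z}/\ell)$.

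We study the problem of deciding which of the varieties $M_\Gamma$ are of general type. By Theorem 0.1 it concerns the genera $g\leqslant 21$. In each of them there are infinitely many covers, and no classification of the subgroups $\Gamma$ is available, even of the normal ones.\vspace{0.3cm}

{\bf 0.2. Earlier results.} The idea that high ramification along the boundary forces general type goes back to Tai and Mumford, see \cite[\S 4]{Mum}. Abelian levels can be treated by Siegel modular forms. For instance, the moduli space of abelian threefolds of level $\ell\geqslant 3$ is of general type \cite{Hul}, and so is $M_\Gamma$ for $\Gamma=\Mod_3[\ell]$.

Other covers have been studied one family at a time. General type is known for even spin curves when $g\geqslant 9$ \cite{Far}, for odd spin curves when $g\geqslant 12$ \cite{FV}, and for Prym curves of large genus \cite{FL}. It is also known for curves with a line bundle of order 3 when $g\geqslant 12$ \cite{CEFS}, and for curves with an $S_3$-cover when $g\geqslant 13$ is odd \cite{Gal}. Results that apply to arbitrary covers, such as those of \cite{CMZ}, give {\it logarithmic} general type. That property does not exclude rationality.\vspace{0.3cm}

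{\bf 0.3. The main results.} For Galois covers we solve the problem in every genus $g\geqslant 3$.

{\bf Theorem 0.2.} {\it Let $g\geqslant 3$ and let $\Gamma\neq\Mod_g$ be a normal subgroup of finite index. Then $M_\Gamma$ is of general type, unless $g=3$ and $\Gamma=\Mod_3[2]$.}

In the exceptional case $M_\Gamma$ is birational to the moduli space of seven ordered points in the plane \cite[Chapter IX]{DO}, so it is rational.

{\bf Corollary 0.1.} {\it Among the non-trivial Galois covers $M_\Gamma\to M_g$ with $g\geqslant 3$, exactly one is uniruled.}

For $g\geqslant 4$ normality can be replaced by a much weaker condition. Let $T\in\Mod_g$ be the Dehn twist about a non-separating simple closed curve. All such twists are conjugate, and $2g+1$ of them generate $\Mod_g$, see \cite{FM}.

{\bf Definition 0.1.} The number $\fix(\Gamma)\in[0,1]$ is the proportion of the cosets in $\Mod_g/\Gamma$ that are fixed by $T$. The {\it monodromy group} of $\Gamma$ is the image of $\Mod_g$ in the group of permutations of these cosets.

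Thus $\fix(\Gamma)=0$ if and only if $\Gamma$ contains no non-separating Dehn twist. Every proper normal subgroup has this property.

{\bf Theorem 0.3.} {\it There is an absolute constant $\varepsilon>0$ such that $M_\Gamma$ is of general type for every $g\geqslant 4$ and every subgroup $\Gamma\subset\Mod_g$ of finite index with $\fix(\Gamma)<\varepsilon$.}

{\bf Corollary 0.2.} {\it There are only finitely many pairs $(g,\Gamma)$ with $g\geqslant 4$ such that the monodromy group of $\Gamma$ is simple and not alternating, and $M_\Gamma$ is not of general type.}\vspace{0.3cm}

{\bf 0.4. Examples.} The first example gives covers that do not come from abelian levels. The second one shows that some condition on $\Gamma$ is needed.

{\bf Example 0.1.} By \cite{MR}, for each $g\geqslant 3$ there are infinitely many $n$ such that $\Mod_g$ surjects onto ${\rm PSL}_n({\mathbb F}_q)$ for infinitely many primes $q$. The surjections come from quantum representations. By Theorem 0.2 all their kernels define varieties of general type. For $g\geqslant 4$, by Corollary 0.2, so do the preimages of all proper subgroups of these groups, with finitely many exceptions.

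{\bf Example 0.2.} Let $\Gamma$ be the stabilizer of an odd theta characteristic. Then $M_\Gamma$ is uniruled for $g\leqslant 11$ \cite{FV}. Here $T$ fixes roughly one half of the cosets.\vspace{0.3cm}

{\bf 0.5. The plan of the paper and general remarks.} In \S 1 we express the canonical class of a non-singular model of $M_\Gamma$ as a big class plus a sum of local terms, one for each prime divisor. Each term is controlled by an automorphism of a stable curve. In \S 2 we list the automorphisms for which the term might be negative. In \S 3 we go through the list and prove the statements of Subsection 0.3.

A Galois cover adds at least one half of its branch divisor to the canonical class, and one has to check that this gain is not lost on exceptional divisors. Pukhlikov \cite{Pukh} uses this principle to describe rationally connected cyclic covers of Fano-Mori fibre spaces. Our check is a weighted version of the Reid--Tai analysis of Harris and Mumford \cite[\S 1]{HM}. The use of theta constants to construct pluricanonical forms is due to Freitag \cite{Fre}. Fixed point ratios were applied to covers of curves by Guralnick and Thompson \cite{GT}, and to subgroups of ${\rm Sp}_4({\mathbb Z})$ by Borisov \cite{Bor}.

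We do not treat genus 2. We also do not prove that only finitely many of {\it all} the covers $M_\Gamma$ fail to be of general type. For $g\geqslant 4$ Theorem 0.3 reduces that question to subgroups with $\fix(\Gamma)\geqslant\varepsilon$. The classification of finite simple groups is used only in Corollary 0.2.

\section{The canonical class of a cover}

In this section we attach a rational number $b(E)$ to every prime divisor $E$ on a model of $M_\Gamma$. If all these numbers are at least 1, then $M_\Gamma$ is of general type.\vspace{0.3cm}

{\bf 1.1. Divisorial classes on the moduli stack.} Let $\overline{\cal M}_g$ be the stack of stable curves, of dimension $m=3g-3$, and $\overline M_g$ its coarse space. Denote by $\lambda$ the Hodge class and by
$$
\delta=\delta_0+\delta_1+\dots+\delta_{[g/2]}
$$
the boundary divisor of the stack. The image of $\delta_0$ in $\overline M_g$ is denoted by $\Delta_0$. The class $\lambda$ is big, since it is the pull back of an ample class under the Torelli morphism to the Satake compactification. By \cite[\S 2]{HM},
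$$
K_{\overline{\cal M}_g}+\delta=13\lambda-\delta.
$$
By \cite{Te} (see also \cite{Far}), the closure of the locus of curves with a vanishing theta constant supports an effective divisor $\Theta$ of the class
$$
2^{g-3}\Bigl((2^g+1)\lambda-2^{g-3}\delta_0-\sum_{i\geqslant 1}(2^i-1)(2^{g-i}-1)\delta_i\Bigr).
$$
For $g=3$ this is the class $9\lambda-\delta_0-3\delta_1$ of the reduced hyperelliptic divisor $H$ on the stack, see \cite[Chapter 3]{HMo}.

For $g\geqslant 4$ set
\begin{equation}\label{Z4}
\eta=1-\frac{12}{2^g},\qquad
Z=\frac32\cdot 2^{6-2g}\,\Theta+\frac12\delta_0+\sum_{i\geqslant 1}c_i\delta_i,
\end{equation}
where $c_i=12(1-2^{-i})(1-2^{i-g})-1$. Note that $c_i>4$ for $1\leqslant i\leqslant g/2$. For $g=3$ set
\begin{equation}\label{Z3}
\eta=\frac25,\qquad Z=\frac75H+\frac25\delta_0+\frac{16}{5}\delta_1.
\end{equation}
In both cases $\eta>0$, the divisor $Z$ is effective, and
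\begin{equation}\label{split}
13\lambda-\delta\sim_{\mathbb Q}\eta\lambda+Z.
\end{equation}

{\bf 1.2. The local model at a prime divisor.} Let $X$ be a non-singular projective variety birational to $M_\Gamma$, such that the natural map $f\colon X\to\overline M_g$ is a morphism. Choose a dense open set $X^\circ$, common to $X$ and $M_\Gamma$, that lies over the locus of smooth curves without automorphisms. It carries a family of curves whose monodromy is contained in $\Gamma$.

Let $E\subset X$ be a prime divisor. Take a small polydisc with coordinates $(t,z_2,\dots,z_m)$, centred at a general point of $E$, such that $E=\{t=0\}$ and the set $\{t\neq 0\}$ lies in $X^\circ$. By the stable reduction theorem, after a substitution $t=\tau^N$ the family extends to a family of stable curves. Let $C$ be its fibre over the origin.

The extension is unique. Hence the rotation $\gamma\colon\tau\mapsto\exp(2\pi i/N)\tau$ lifts to the family and induces an automorphism $\sigma$ of $C$. The classifying map $\varphi$ from the polydisc with coordinates $(\tau,z)$ to the Kuranishi space $\Def(C)$ satisfies
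$$
\varphi\circ\gamma=\sigma\circ\varphi.
$$
If $\sigma^k=1$, then $\varphi$ descends to the quotient by $\gamma^k$. So we may assume that $N$ is the order of $\sigma$.

Write $\ord_E=\frac1N\ord_\tau$. For a divisor on the stack, the value of $\ord_E$ on its local equation is the coefficient of $E$ in its pull back to $X$. For a node $e\in C$ let $t_e=0$ be the equation in $\Def(C)$ of the locus where this node persists, and set
$$
w_e=\ord_E\varphi^*t_e.
$$
Then $\ord_E\delta_0$ is the sum of $w_e$ over the non-separating nodes, and $\ord_E(\delta-\delta_0)$ is the sum over the separating ones.

Let $\Omega$ be a generator of $\Omega^m_{\Def(C)}(\log\delta)$. Write
$$
\varphi^*\Omega=u\,\frac{dt}{t}\wedge dz_2\wedge\dots\wedge dz_m
$$
and set
$$
a(E)=\ord_Eu,\qquad b(E)=a(E)+\ord_EZ.
$$
Pulling back a rational pluricanonical form, we get
$$
K_X\sim_{\mathbb Q}f^*(13\lambda-\delta)+\sum_E(a(E)-1)E,
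$$
where the sum is finite. Together with (\ref{split}) this gives
\begin{equation}\label{main}
K_X\sim_{\mathbb Q}\eta f^*\lambda+\sum_E(b(E)-1)E.
\end{equation}

{\bf 1.3. Lower bounds.} The {\it age} of a linear operator of finite order with eigenvalues $\exp(2\pi ia_j)$, $0\leqslant a_j<1$, is the sum $\sum a_j$. It is additive in exact sequences. The fibre of $\Omega^1_{\Def(C)}(\log\delta)$ at the origin is $H^0(C,\omega_C^{\otimes 2})$. We denote by $\age(\sigma)$ the age of $\sigma^*$ on this space.

{\bf Proposition 1.1.} {\it {\rm (i)} The inequality $a(E)\geqslant\age(\sigma)$ holds.

{\rm (ii)} If $r\geqslant 1$ and $\sigma^r$ is the identity on the components of $C$ passing through a node $e$, then $w_e\geqslant 1/r$.

{\rm (iii)} If $\sigma=1$, then $a(E)$ and all $w_e$ are integers, and $a(E)\geqslant 1$ when $C$ is smooth. The monodromy around $E$ is then $\prod_eT_e^{w_e}$, where $T_e$ is the Dehn twist about the vanishing cycle of $e$.}

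{\bf Proof.} (i) By averaging, choose a frame $\theta_1,\dots,\theta_m$ of $\Omega^1_{\Def(C)}(\log\delta)$ with $\sigma^*\theta_j=\exp(2\pi ia_j)\theta_j$. Since $\varphi^{-1}(\delta)\subset\{\tau=0\}$, the form $\varphi^*\theta_j$ is a combination of the $\gamma$-invariant forms $d\tau/\tau,dz_2,\dots,dz_m$ with holomorphic coefficients. These coefficients are eigenfunctions of $\gamma^*$ with the eigenvalue $\exp(2\pi ia_j)$, so they are divisible by $\tau^{Na_j}$. Now take $\Omega=\theta_1\wedge\dots\wedge\theta_m$.

(ii) The function $\varphi^*t_e$ vanishes at the origin and has no zeros outside $\{\tau=0\}$. So it equals $\tau^{Nw_e}$ times a unit, and $w_e>0$. The conormal line of $\{t_e=0\}$ at the origin is the tensor product of the cotangent lines to the two branches at $e$, and $\sigma^r$ acts on it trivially. Therefore $(\sigma^r)^*t_e/t_e$ takes the value 1 at the origin. Applying $\varphi^*$, we get $\exp(2\pi irw_e)=1$.

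(iii) Here $N=1$. If $C$ is smooth, then $\varphi^*\Omega$ is holomorphic, so $t$ divides $u$. The last claim is the Picard--Lefschetz theorem. Q.E.D.

\section{Automorphisms of small age}

In this section we describe the automorphisms of stable curves of age less than 1. By Proposition 1.1 (i), only these can give $b(E)<1$.\vspace{0.3cm}

{\bf 2.1. One component.} We use the following remark several times. Suppose that an operator permutes cyclically $k$ summands of dimension $s$. Its eigenvalues are then all the $k$-th roots of $s$ numbers, so its age is at least $s(k-1)/2$.

Let $B$ be a smooth connected projective curve of genus $p$ and $D\subset B$ a finite set with $2p-2+|D|>0$. Let $\rho$ be an automorphism of the pair $(B,D)$ of order $n\geqslant 2$. Denote by $\alpha$ its age on the space
$$
V_B=H^0(B,2K_B+D),\qquad\dim V_B=3p-3+|D|.
$$

{\bf Proposition 2.1.} {\it {\rm (i)} If $n=2$, then
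$$
\alpha=\frac12(p+p'+s-2),
$$
where $p'$ is the genus of $B/\rho$ and $s$ is the number of orbits in $D$.

{\rm (ii)} Assume that $n\geqslant 3$, that $\alpha<1$, and that every orbit in $D$ has length $1$, $2$ or $4$. Then one of the following cases occurs:

{\rm (a)} $p=1$, $|D|=1$, and either $n\in\{3,6\}$ and $\alpha\geqslant\frac13$, or $n=4$ and $\alpha=\frac12$;

{\rm (b)} $p=1$, $|D|=2$, $n=4$ and $\alpha\geqslant\frac34$;

{\rm (c)} $p=0$, $n=4$, the set $D$ contains an orbit of length $4$, and $\alpha\geqslant\frac12$.}

{\bf Proof.} Consider the equivariant exact sequence
$$
0\to H^0(2K_B)\to V_B\to\bigoplus_{x\in D}T_x^*B\to H^0(T_B)^*\to 0.
$$

(i) Each orbit in $D$ contributes the eigenvalue $-1$ exactly once. The involution has $\nu=2p+2-4p'$ fixed points. The Euler characteristic of $2K_B$ is $3p-3$, and its invariant part is $3p'-3+\nu$. The anti-invariant part is therefore $p+p'-2$, which gives the formula.

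(ii) For $p\geqslant 2$ we use \cite[\S 1, Proposition 3]{HM}. It states that a non-trivial automorphism has age at least 1 on $H^0(2K_B)$, unless it is the hyperelliptic involution in genus 2 or 3, or a bielliptic involution in genus 2. As $n\geqslant 3$, we conclude that $p\leqslant 1$.

Let $p=0$. Since $|D|\geqslant 3$, the set $D$ contains a free orbit, so $n=4$. The age on $H^0(T_B)^*$ is 1, whence $\alpha\geqslant\frac32-1$. This is the case (c).

Let $p=1$. If $\rho$ is a translation, then all orbits are free, so $n=4$ and $\alpha\geqslant\frac32$, a contradiction. Hence $\rho$ multiplies the holomorphic 1-form by a root of unity $\zeta$ of order $n\in\{3,4,6\}$. An orbit of length $l$ contributes the eigenvalues $\zeta\xi$ with $\xi^l=1$. To get the eigenvalues on $V_B$ we add $\zeta^2$ to this list and delete one copy of $\zeta$. For $|D|=1$ only $\zeta^2$ remains, and this is the case (a).

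Assume that $|D|\geqslant 2$. If $n=3$, all points of $D$ are fixed, so both $\zeta$ and $\zeta^2$ occur and $\alpha\geqslant 1$. If $n=6$, there is only one fixed point, so $D$ contains an orbit of length 2. Then $\zeta^2$ and $-\zeta=\zeta^4$ occur, and again $\alpha\geqslant 1$. So $n=4$, and $\zeta^2=-1$ contributes $\frac12$. An orbit of length 4 would give a second eigenvalue $-1$, which is impossible. The other $|D|-1$ eigenvalues are thus $\pm i$, and each contributes at least $\frac14$. This is the case (b). Q.E.D.\vspace{0.3cm}

{\bf 2.2. Stable curves.} An {\it elliptic tail} is a smooth component of genus 1 that meets the rest of the curve in one point.

{\bf Proposition 2.2.} {\it Let $C$ be a stable curve of genus $g\geqslant 3$ and $\sigma$ an automorphism of order $N\geqslant 2$ with $\age(\sigma)<1$. Then at least one of the following options holds.

{\rm (S1)} $N=2$, $\age(\sigma)=\frac12$, and $\sigma$ interchanges two nodes.

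{\rm (S2)} For some $r\in\{2,4,6\}$ the automorphism $\sigma^r$ is the identity on both components through some separating node. If $r=4$, then $\age(\sigma)\geqslant\frac12$. If $r=6$, then $\age(\sigma)\geqslant\frac13$ and one of the two components is an elliptic tail on which $\sigma$ has order $3$ or $6$.

{\rm (S3)} $N\in\{2,4\}$, $\age(\sigma)\geqslant 1-\frac1N$, and some component of arithmetic genus $1$ meets the rest of $C$ in exactly two points.

{\rm (S4)} $g=3$, $N=2$, $\age(\sigma)=\frac12$, and either $C\in H$ or $C$ has four nodes.}

{\bf Proof.} Let $B$ run through the components of the normalization of $C$. We call the preimages of the nodes {\it marked points}; they form the sets $D\subset B$. There is an exact sequence
$$
0\to\bigoplus_BV_B\to H^0(C,\omega_C^{\otimes 2})\to\bigoplus_e{\mathbb C}\to 0.
$$
The last map takes the coefficient of $(dx/x)^2$ at each node. This coefficient is the same on the two branches, so $\sigma$ acts on the last term by permuting the nodes.

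As $\age(\sigma)<1$, this permutation is either trivial or a single transposition. Hence every orbit of marked points has length 1, 2 or 4. An orbit of length 4 can only consist of the branches of the two transposed nodes. In particular, Proposition 2.1 applies to every invariant component on which $\sigma$ is non-trivial.

We start with an observation.

$(*)$ {\it If the two components through a separating node are invariant and neither is of type {\rm (c)}, then {\rm (S2)} holds.}

Indeed, suppose that $\sigma$ has order 3 or 6 on one of them. That component is of type (a). The other one is not of type (a), since $g\geqslant 3$, and not of type (b), since $\frac13+\frac34>1$. So $\sigma^2$ is the identity on it, and we take $r=6$. Otherwise both orders divide 4, and a component on which the order is 4 contributes at least $\frac12$. This proves $(*)$.

{\it Case 1: two nodes are interchanged.} They contribute $\frac12$, so the age on $\bigoplus V_B$ is less than $\frac12$. Thus the types (b) and (c) do not occur. If the type (a) occurs, we apply $(*)$. We may therefore assume that $\sigma^2$ is the identity on every invariant component.

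Let $B$ belong to a cycle of $k\geqslant 2$ components. Then $V_B=0$, so $B$ is rational with three marked points. The cycle carries $3k\geqslant 6$ marked points, and the lengths of their orbits are divisible by $k$. At most four marked points have orbits of length greater than 2, so $k=2$.

Suppose that $\sigma^2$ is not the identity on $B$. Then it interchanges two of the marked points of $B$. They are the two branches of one node, because $\sigma^2$ fixes every node. Their orbit has length 4, so the third marked point lies on a fixed node, which must join $B$ to $\sigma(B)$. Then $C$ is a union of two nodal rational curves meeting in one point, and $g=2$. This contradiction shows that $\sigma^2=1$, and we get (S1).

{\it Case 2: all nodes are fixed, and $\sigma(B)\neq B$ for some $B$.} Every node on $B$ joins $B$ to $\sigma(B)$. So $C$ has just these two components, and $\sigma$ interchanges them. Now $\dim V_B\leqslant 1$ and $g=2p+|D|-1\geqslant 3$. The only possibility is $p=0$, $|D|=4$. Then $\sigma^2$ fixes four points on each component, so $\sigma^2=1$, and we get (S4).

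{\it Case 3: all nodes and all components are invariant.} The type (c) does not occur. Every orbit of marked points of length 2 consists of the two branches of a node.

Assume first that $C$ is irreducible. The type (a) is impossible because $|D|$ is even, and the type (b) would give $g=2$. So $N=2$, and Proposition 2.1 (i) gives
$$
3\leqslant g=p+\frac12|D|\leqslant p+s\leqslant 3-p'.
$$
Hence $g=3$, $p'=0$, and all orbits in $D$ have length 2. The curve $C$ is obtained from a double cover of ${\mathbb P}^1$ by identifying some pairs of conjugate points, so $C\in H$. This is (S4).

Assume now that $C$ is reducible, and let $B$ be a component on which $\sigma$ is non-trivial. The points where $B$ meets other components are fixed. There are at most two fixed marked points on $B$. This is clear for the types (a), (b) and for $p=0$. For an involution with $p\geqslant 1$ it follows from $p+p'+s\leqslant 3$. If there is exactly one such point, it gives a separating node, and we apply $(*)$.

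In the remaining case every such $B$ has exactly two fixed marked points. They are not glued to each other, as $C$ is connected, so both lie on other components. Either $B$ is of type (b), or $\sigma|_B$ is an involution with $(p,s)=(1,2)$ or $(0,3)$. In each case the image of $B$ in $C$ has arithmetic genus 1, and $\alpha\geqslant 1-\frac1n\geqslant\frac12$. So there is only one such component, $N=n$, and we get (S3). Q.E.D.

\section{Covers of general type}

In this section we estimate the numbers $b(E)$ and prove Theorems 0.2 and 0.3 and Corollary 0.2.\vspace{0.3cm}

{\bf 3.1. The case $g\geqslant 4$.} Let $U\subset X$ be the sum of the prime divisors that dominate $\Delta_0$ and along which $f$ is unramified. A general curve in $\Delta_0$ has no automorphisms, and the monodromy around $\Delta_0$ is the twist $T$. Therefore
\begin{equation}\label{degU}
\deg(U/\Delta_0)=d\cdot\fix(\Gamma).
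\end{equation}

{\bf Proposition 3.1.} {\it For $g\geqslant 4$ and any subgroup $\Gamma$ of finite index, the class
$$
K_X+\frac12U-\eta f^*\lambda
$$
is represented by an effective ${\mathbb Q}$-divisor.}

{\bf Proof.} By (\ref{main}) it suffices to show that $b(E)\geqslant 1$ for $E\not\subset U$, and $b(E)\geqslant\frac12$ for $E\subset U$. By (\ref{Z4}), a non-separating node contributes at least $\frac12w_e$ to $\ord_EZ$, and a separating node at least $4w_e$.

Let $\sigma\neq 1$. By Proposition 1.1 (i) we may assume that $\age(\sigma)<1$, so one of the options (S1), (S2), (S3) holds. Proposition 1.1 gives the following lower bounds for $b(E)$:
$$
\begin{array}{ll}
\mbox{(S1):} & \frac12+\frac12\left(\frac12+\frac12\right)=1,\\[4pt]
\mbox{(S2), $r\leqslant 4$:} & 4\cdot\frac14=1,\\[4pt]
\mbox{(S2), $r=6$:} & \frac13+4\cdot\frac16=1,\\[4pt]
\mbox{(S3):} & 1-\frac1N+\frac12\left(\frac1N+\frac1N\right)=1.
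\end{array}
$$

Let $\sigma=1$. By Proposition 1.1 (iii) we have $b(E)\geqslant 1$, except possibly when $a(E)=0$ and $C$ has a single node $e$, which is non-separating and has $w_e=1$. In that case $b(E)\geqslant\frac12$. Moreover, the Jacobian of $\varphi$ does not vanish at a general point of $E$, so $E\subset U$. Q.E.D.

If $\Gamma$ is a proper normal subgroup, then $\fix(\Gamma)=0$, and $U=0$ by (\ref{degU}). Since $f^*\lambda$ is big, so is $K_X$. This proves Theorem 0.2 for $g\geqslant 4$.\vspace{0.3cm}

{\bf 3.2. The case $g=3$.} Let $\Gamma$ be a normal subgroup of finite index, different from $\Mod_3$ and $\Mod_3[2]$. By \cite{Hum} the normal closure of $T^2$ is $\Mod_3[2]$. The quotient ${\rm Sp}_6({\mathbb F}_2)$ is simple, so
\begin{equation}\label{square}
T^2\notin\Gamma.
\end{equation}

{\bf Proposition 3.2.} {\it For this subgroup, $b(E)\geqslant 1$ for every prime divisor $E\subset X$.}

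{\bf Proof.} By (\ref{Z3}), a non-separating node contributes at least $\frac25w_e$ to $\ord_EZ$, and a separating node at least $\frac{16}{5}w_e$. If $C\in H$, then the whole of $E$ lies over $H$, because we chose a general point of $E$. In that case $H$ gives a further contribution of at least $\frac{7}{5N}$.

Note that $C\in H$ whenever $C$ is a union of two connected subcurves of arithmetic genus 1 meeting in two points. Indeed, two points on a smooth curve of genus 1 form a fibre of a double cover of ${\mathbb P}^1$. So $C$ is an admissible double cover if both subcurves are smooth, and the other curves of this kind are limits of those.

Let $\sigma=1$. Then $b(E)\geqslant 1$ if $C$ is smooth, if $C$ has a separating node, or if $\sum w_e\geqslant 3$. In the remaining cases the monodromy $h\in\Gamma$ around $E$ is $T_x$, $T_x^2$ or $T_xT_y$, where $x,y$ are disjoint non-separating curves. The first two are excluded by (\ref{square}). If $x\cup y$ separates the surface, then $C\in H$ and $b(E)\geqslant\frac75$. If it does not, choose a third curve $z$, disjoint from both, such that $x\cup y\cup z$ does not separate. The elements $T_xT_z$ and $T_yT_z$ are conjugate to $h$, so
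$$
T_x^2=(T_xT_y)(T_xT_z)(T_yT_z)^{-1}\in\Gamma.
$$
This contradicts (\ref{square}).

Let $\sigma\neq 1$. We may assume that $\age(\sigma)<1$ and consider the four options of Proposition 2.2.

(S1) Every node has $w_e\geqslant\frac12$. So $b(E)>1$ if there is a separating node or if there are at least three nodes. Let $C$ have exactly two nodes, both non-separating. If $C$ were irreducible, we would have $p=1$ and $s=2$, so that $\alpha\geqslant\frac12$ and $\age(\sigma)\geqslant 1$. Hence $C$ consists of two curves of genus 1 meeting in two points. Then $C\in H$ and $b(E)\geqslant\frac12+\frac{7}{10}$.

(S2) For $r=2$ we get $b(E)\geqslant\frac85$, and for $r=4$ we get $b(E)\geqslant\frac12+\frac45$. We show that $r=6$ cannot occur, by a standard commutator argument, cf. \cite{LM}.

The elliptic tail gives a one-holed torus in a nearby smooth fibre. The monodromy $h\in\Gamma$ around $E$ preserves this torus and acts on its first homology as $\sigma^{\pm 1}$, hence with order 3 or 6. An element of ${\rm SL}_2({\mathbb Z})$ of such an order maps some vector to one that forms a basis with it. So there is a simple closed curve $x$ meeting $h(x)$ once. As $\Gamma$ is normal,
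$$
T_xT_{h(x)}^{-1}=(T_xhT_x^{-1})h^{-1}\in\Gamma.
$$
Therefore the twists about any two curves meeting once have the same image in $\Mod_3/\Gamma$. It follows that this quotient is cyclic. It is then trivial, because $\Mod_3$ is perfect \cite{FM}. This contradicts the choice of $\Gamma$.

(S3) If the two points are separating nodes, then $b(E)\geqslant\frac{16}{5}\cdot\frac24>1$. Otherwise the rest of $C$ is connected and has arithmetic genus 1. Then $C\in H$ and $b(E)\geqslant 1-\frac1N+\frac{7}{5N}>1$.

(S4) If $C\in H$, then $b(E)\geqslant\frac12+\frac{7}{10}$. If $C$ has four nodes, then $b(E)\geqslant\frac12+\frac45$. Q.E.D.

By (\ref{main}) the class $K_X$ is big. The proof of Theorem 0.2 is complete.\vspace{0.3cm}

{\bf 3.3. Covers with few unramified sheets.} We now prove Theorem 0.3. By Theorem 0.1 it is enough to find $\varepsilon$ for each fixed $g\geqslant 4$.

Choose a resolution $Y\to\overline M_g$ and a divisor with simple normal crossings on $Y$, whose complement is an open subset of the locus of smooth curves without automorphisms. The strict transform $\Delta$ of $\Delta_0$ is one of the components of this divisor. Take a very ample divisor $A$ on $Y$ such that $|A+\Delta|$ is base point free. Since $\lambda$ is big, there is an integer $k\geqslant 1$ such that $k\eta\lambda-A$ is ${\mathbb Q}$-effective on $Y$. Set
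$$
\varepsilon=\frac{(A^m)}{mk(k+1)^{m-1}(A^{m-1}\cdot\Delta)}.
$$
None of these choices depends on $\Gamma$.

Let $\pi\colon X'\to Y$ be the normalization of $Y$ in the function field of $M_\Gamma$, and take for $X$ a resolution of $X'$. The divisor $U$ is the strict transform of a divisor $U'\subset X'$. Let $\widetilde U$ be the normalization of $U'$. For $l\geqslant 1$ denote by
$$
F_j\subset H^0(X',l\pi^*A)
$$
the subspace of sections vanishing to order at least $j$ along every component of $U'$.

{\bf Proposition 3.3.} {\it For $0\leqslant j<kl$ the inequality
$$
\dim F_j/F_{j+1}\leqslant h^0(\widetilde U,(k+1)l\,\pi^*A)
$$
holds.}

{\bf Proof.} Take a point of $U'$. Near its image choose coordinates $y_1,\dots,y_m$ on $Y$ such that $\Delta=\{y_1=0\}$ and $\pi$ is unramified outside $\{y_1\cdots y_m=0\}$. The germ of $X'$ at our point is a quotient of the Kummer cover $y_i=v_i^M$ for some $M$. In particular, the preimage of $\Delta$ in this germ is irreducible, so it coincides with the germ of $U'$.

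The function $y_1$ vanishes to order 1 along $U'$. A function vanishing to order at least $j$ along $U'$ is therefore divisible by $y_1^j$ on the Kummer cover, and hence on $X'$. Dividing by $y_1^j$ and restricting to $\widetilde U$, we obtain an injection
$$
F_j/F_{j+1}\hookrightarrow H^0(\widetilde U,\pi^*(lA-j\Delta)).
$$
It remains to multiply by a general section of the base point free divisor $j(A+\Delta)+(kl-j)A$. Q.E.D.

By (\ref{degU}) and the asymptotic Riemann--Roch theorem, $\dim F_{kl}$ is at least
$$
\frac{d\,l^m}{m!}\Bigl((A^m)-\fix(\Gamma)\,mk(k+1)^{m-1}(A^{m-1}\cdot\Delta)\Bigr)+O(l^{m-1}).
$$
If $\fix(\Gamma)<\varepsilon$, the leading coefficient is positive. Then $A_X-kU$ is big, where $A_X$ is the pull back of $A$ to $X$. By Proposition 3.1 and the choice of $k$, the difference $kK_X-(A_X-kU)$ is ${\mathbb Q}$-effective. So $K_X$ is big, which proves Theorem 0.3.\vspace{0.3cm}

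{\bf 3.4. Simple monodromy groups.} It remains to prove Corollary 0.2. By Theorem 0.1 we may fix $g\geqslant 4$. Let $G$ be the monodromy group of $\Gamma$. As $\Mod_g$ is finitely generated, only finitely many $\Gamma$ have $|G|$ below a given bound. By Theorem 0.3 and the classification of finite simple groups, it suffices to show that $\fix(\Gamma)\to 0$ when $G$ is of Lie type and $|G|\to\infty$.

Let $x\in G$ be the image of $T$. It is non-trivial, since $2g+1$ of its conjugates generate $G$. The permutation character on the cosets contains the trivial character once. Hence
$$
\fix(\Gamma)\leqslant\frac1d+\max_{\chi\neq 1}\frac{|\chi(x)|}{\chi(1)},
$$
where $\chi$ runs through the irreducible characters of $G$. Here $d\to\infty$, because $|G|\leqslant d!$.

Let $G$ be defined over ${\mathbb F}_q$. By \cite{Gl} the maximum is at most $cq^{-1/2}$ for an absolute constant $c$. So we may assume that $q$ is bounded. Then $G$ is a classical group, and the dimension $n$ of its natural module tends to infinity.

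Let $\nu$ be the least codimension of an eigenspace of a lift of $x$ in that module over $\overline{\mathbb F}_q$. If $(2g+1)\nu<n$, then the lifts of the $2g+1$ generators have a common eigenvector. This is impossible, as the module is absolutely irreducible. Thus $\nu\geqslant n/(2g+1)$. By \cite[Theorem 1.2.1]{LST}, for every $\chi\neq 1$
$$
\frac{|\chi(x)|}{\chi(1)}<q^{-\sqrt{\nu}/481},
$$
and the right hand side tends to zero. This proves Corollary 0.2.

\end{document}
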